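\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{\textsc{Site Percolation on Nonamenable Graphs and the Triangle Condition Beyond Nonamenability}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
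\maketitle

\begin{abstract}
We prove that Bernoulli site percolation on every nonamenable quasi-transitive graph has $p_c<p_{2\to2}\le p_u$. This settles the nonuniqueness conjecture of Benjamini and Schramm for sites, the bond case having been settled recently by OpenAI. Our proof is quantitative: for instance, bond percolation on a transitive graph of degree $d$ and Cheeger constant $h>0$ has $p_u-p_c\ge d^{-1}\exp(-Ch^{-7/2})$ with $C$ universal. It also applies to many amenable graphs. We obtain the triangle condition on every Cayley graph of every solvable or linear group of exponential growth, and on every quasi-transitive graph whose isoperimetric profile decays no faster than $(\log v)^{-2/7}$. As an application, we disprove Hutchcroft's conjecture that $p_{q\to q}$ is strictly increasing on $[1,2]$.
\end{abstract}

\section{Introduction}

Let $G$ be an infinite, connected, locally finite, simple graph. \textbf{Bernoulli site percolation} declares each vertex of $G$ to be \textbf{open} independently with probability $p$, and \textbf{Bernoulli bond percolation} does the same for the edges. The components of the open subgraph are its \textbf{clusters}. In either model, $p_c$ is the infimum of those $p$ at which there is almost surely an infinite cluster, and $p_u$ is the infimum of those at which there is almost surely exactly one. We always take $G$ to be \textbf{quasi-transitive}, meaning that its automorphism group has finitely many orbits. The \textbf{isoperimetric profile} of $G$ is
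\[
h(v)=\inf\Bigl\{\frac{|\partial_E W|}{\sum_{x\in W}\deg(x)}: W\subseteq V(G),\ 0<|W|\le v\Bigr\},
\]
where $\partial_EW$ consists of the edges leaving $W$. The \textbf{Cheeger constant} is $h=\inf_v h(v)$, and $G$ is \textbf{nonamenable} when $h>0$.

\begin{conjecture}[Benjamini and Schramm \cite{BS96}]\label{conj:BS}
A quasi-transitive graph has $p_c<p_u$ exactly when it is nonamenable.
\end{conjecture}

Amenable graphs have $p_c=p_u$ by the argument of \cite{BK,GKN}. The standing model in \cite{BS96} is site percolation. This is the stronger form of the conjecture, since bond percolation on $G$ is site percolation on its line graph.

Write $\tau_p(x,y)$ for the probability that $x$ and $y$ lie in the same cluster, and $T_p$ for the matrix with these entries. Hutchcroft \cite{Hhyp} approached Conjecture~\ref{conj:BS} through the thresholds
\[
p_{q\to q}=\sup\bigl\{p: T_p\text{ is bounded on }\ell^q(V(G))\bigr\}.
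\]
They satisfy $p_c=p_{1\to1}\le p_{q\to q}\le p_{2\to2}\le p_u$, the last inequality because uniqueness and Harris's inequality force $\inf\tau_p>0$. If $p_c<p_{2\to2}$, then the \textbf{triangle condition}
\[
\nabla_{p_c}:=\sup_x\sum_{y,z}\tau_{p_c}(x,y)\tau_{p_c}(y,z)\tau_{p_c}(z,x)<\infty
\]
of Aizenman and Newman \cite{AN} holds as well. Unlike nonuniqueness, this criterion for mean-field behaviour is not expected to need nonamenability; see \cite[\S1]{HL2}.

\begin{conjecture}\label{conj:tri}
The triangle condition holds on every transitive graph whose volume growth is at least seven-dimensional.
\end{conjecture}

The main theorem of \cite{Hhyp} is that bond percolation on a nonamenable, Gromov hyperbolic, quasi-transitive graph has $p_c<p_{q\to q}$ for $1<q<\infty$. Hyperbolicity was removed in a recent preprint of OpenAI \cite{OAIu}, which also treats bond percolation and states no estimate on the gap. Our first theorem covers site percolation, and thus completes the proof of Conjecture~\ref{conj:BS}. It also gives a gap that is uniform over graphs.

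\begin{thm}\label{thm:nonamenable}
Let $G$ be a quasi-transitive graph with maximum degree $d$ and Cheeger constant $h>0$, and let $1<q<\infty$. For both site and bond percolation on $G$,
\[
p_u\ge p_{q\to q}\ge p_c+\frac1d\exp\bigl(-Ch^{-7/2}\bigr)
\qquad\text{and}\qquad
\|T_{p_c}\|_{q\to q}\le\exp\bigl(Ch^{-7/2}\bigr).
\]
Here $C$ depends only on $q$, $d$ and the number of orbits. For bond percolation on a transitive graph, $C$ depends only on $q$.
\end{thm}

There is a long-range version too; see Remark~\ref{rem:long}. Our second theorem takes the triangle condition beyond the nonamenable setting.

\begin{thm}\label{thm:triangle}
Let $G$ be a quasi-transitive graph, and suppose that either
\begin{enumerate}
\item[\emph{(a)}] $h(v)\ge c(\log 2v)^{-2/7}$ for some $c>0$ and all $v\ge1$, or
\item[\emph{(b)}] $G$ is a Cayley graph of a group having a virtually solvable quotient of exponential growth.
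\end{enumerate}
Then both site and bond percolation on $G$ satisfy $\sup_x\sum_y\tau_{p_c}(x,y)^r<\infty$ for every $r>1$. In particular, $\nabla_{p_c}<\infty$.
\end{thm}

The range of $r$ is optimal, as the sum always diverges at $r=1$. Case (b) includes $\Z_2\wr\Z$, the Baumslag--Solitar groups $\mathrm{BS}(1,n)$ with $n\ge2$, and the lattices in Sol. By the Tits alternative \cite{Tits}, every finitely generated linear group of exponential growth falls under (a) or (b). Case (a) has amenable examples as well, such as $\Z_2\wr H$ for any amenable group $H$ of at least quartic growth \cite{CSC,Erschler}. To our knowledge, no amenable group was previously known to satisfy the triangle condition on all of its Cayley graphs. We do not prove Conjecture~\ref{conj:tri}, even for all graphs of exponential growth; the obstacle is described in Section~\ref{sec:closing}.

\medskip

Earlier work on Conjecture~\ref{conj:BS} needed further hypotheses. Pak and Smirnova-Nagnibeda \cite{PSN} treated a suitably chosen Cayley graph of each nonamenable group, Benjamini and Schramm \cite{BS01} treated planar graphs, and Gaboriau \cite{Gab} treated unimodular graphs with nonconstant harmonic Dirichlet functions. Hutchcroft handled the nonunimodular \cite{Hnonuni} and hyperbolic \cite{Hhyp} cases, and Choi and Seo \cite{CS} extended the latter method to acylindrically hyperbolic groups. The general bond theorem \cite{OAIu} combines \cite{Hnonuni} with a new argument for unimodular graphs, which uses the spectral gap of the random walk. On the amenable side, the triangle condition was proven for high-dimensional Euclidean lattices by Hara and Slade \cite{HS}. For unimodular graphs of exponential growth, a power-law bound on the critical cluster size, with a non-sharp exponent, appears in \cite{Hloc}.

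The known consequences of the triangle condition \cite{AN,BA}, which are adapted to quasi-transitive graphs in \cite[\S7]{Hnonuni}, now give the following. Here $K_x$ is the cluster of $x$.

\begin{corollary}[Mean-field exponents]
Bond percolation on any graph as in Theorem~\ref{thm:triangle} satisfies
\[
\bE_{p_c-\eps}|K_x|\asymp\eps^{-1},\qquad
\bP_{p_c+\eps}(|K_x|=\infty)\asymp\eps,\qquad
\bP_{p_c}(|K_x|\ge n)\asymp n^{-1/2}
\]
as $\eps\downarrow0$ and $n\to\infty$, where $\asymp$ means that the ratio is bounded away from $0$ and $\infty$.
\end{corollary}

Finally, Conjecture 6.2 of \cite{Hhyp} would strengthen the inequality $p_c<p_{q\to q}$ by asserting that $p_{q\to q}$ is strictly increasing in $q\in[1,2]$ on every nonamenable quasi-transitive graph. Theorem~\ref{thm:triangle} supplies counterexamples.

\begin{corollary}\label{cor:flat}
For every $q_0\in(1,2)$ there is a nonamenable quasi-transitive graph on which the bond threshold $p_{q\to q}$ is constant for $q\in[q_0,2]$.
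\end{corollary}

\subsection{Organisation and overview}

Section~\ref{sec:hyper} places both models in the setting of hypergraphs and collects the tools we need. The only recent one is the gluing inequality conjectured by Kozma and Nitzan \cite{KN} and proven in 2026. Section~\ref{sec:geometry} turns each of our geometric hypotheses into a way of measuring finite sets, under which removing the outer layer of a set shrinks it by a definite factor.

The main step is in Section~\ref{sec:escape}. Crossing $k$ layers along a prescribed path has probability exponentially small in $k$. We show that near $p_c$ the probability of crossing is at least about $\exp(-k^{0.774})$. Suppose that some number of layers can be crossed with probability $\eta$, at a parameter where the susceptibility is about $1/\eta$. By the gluing inequality, eight times as many can be crossed with probability $\eta^8$. Now raise the parameter. Each point of a large cluster offers another attempt at this crossing, and overcounting the attempts costs only a factor of about $\eta^2$. A cluster of size $\eta^{-10}$ is therefore enough, and near $p_c$ such clusters have probability at least about $\eta^5$. Thus the number of layers is multiplied by $8$ while the exponent is multiplied by $5$.

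In Section~\ref{sec:analysis} we deduce that the clusters meeting a set $B$ have expected total size at least $\chi^{9/10}|B|$, where $\chi$ is the susceptibility. This bounds $p_c-p$ in terms of $\chi$. Through a second use of the gluing inequality, it also gives a weak-type $(1,1)$ bound on $T_p$, from which both theorems follow. Section~\ref{sec:closing} contains the proof of Corollary~\ref{cor:flat} and some open problems.

The plan of showing that $(p_c-p)\|T_p\|_{q\to q}$ becomes small is that of \cite{Hhyp}. The argument of \cite{OAIu} also starts with an amplification, which produces connections that spread out faster than their probability decays, and uses them to obtain a differential inequality for $\chi$. Our Proposition~\ref{prop:escape} has a similar role, but its proof and the later steps are different. We use neither unimodularity nor the absence of infinite clusters at $p_c$.

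\section{Percolation on hypergraphs}\label{sec:hyper}

A \textbf{weighted hypergraph} consists of a countably infinite set $V$ of \textbf{points}, a countable family $\cE$ of nonempty subsets of $V$ called \textbf{hyperedges}, and weights $J_e>0$. We assume that
\[
|e|\le\Delta\quad(e\in\cE)\qquad\text{and}\qquad\sum_{e\ni x}J_e\le1\quad(x\in V).
\]
We fix a group $\Gamma$ of weight-preserving automorphisms with finitely many orbits on $V$, and write $[x]$ for the orbit of $x$. Let $\partial W$ be the set of hyperedges meeting both $W$ and $V\setminus W$, and let $J(\partial W)$ be their total weight.

Under $\bP_\beta$, each $e$ is open independently with probability $p_e=1-e^{-\beta J_e}$. Note that
\begin{equation}\label{eq:pe}
\beta J_e(1-p_e)\le p_e\le\beta J_e.
\end{equation}
A \textbf{path} of length $k\ge0$ is a sequence $x_0,e_1,x_1,\ldots,e_k,x_k$ with distinct $e_i$ and with $x_{i-1},x_i\in e_i$. Open paths define the relation $\lr$, the clusters $K_x$, the two-point function $\tau_\beta$ and the matrix $T_\beta$. The \textbf{intrinsic distance} between two points is the least length of an open path joining them, and $\operatorname{rad}(K_x)$ is the supremum of the intrinsic distances from $x$ to points of $K_x$. Set
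\[
\chi_\beta(x)=\bE_\beta|K_x|,\qquad
\chi_\beta=\max_x\chi_\beta(x),\qquad
\beta_c=\sup\{\beta:\chi_\beta<\infty\},\qquad
\vartheta=\inf_{x,\ \beta<\beta_c}\frac{\bE_\beta|K_x\cap[x]|}{\chi_\beta}.
\]
We assume throughout that $\vartheta>0$. If $\Gamma$ is transitive then $\vartheta=1$. Since $T_\beta$ is symmetric, $\|T_\beta\|_{q\to q}\le\|T_\beta\|_{1\to1}=\chi_\beta$ for all $q\in[1,\infty]$.

Let $G$ have maximum degree $d$, and let $\Gamma$ act quasi-transitively on $G$. The \textbf{bond hypergraph} is $G$ itself, with all weights equal to $J=1/d$ and with $\Delta=2$. The \textbf{site hypergraph}, used also in \cite{OAIc}, has point set $V(G)\sqcup E(G)$. Each vertex $x$ of $G$ contributes a hyperedge $e_x$ of weight $J=1/2$, consisting of $x$ and the edges at $x$, so that $\Delta=d+1$. In both cases $\tau_\beta(x,y)=\tau_p(x,y)$ for distinct vertices $x,y$ of $G$, where $p=1-e^{-\beta J}$.

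\begin{lemma}\label{lem:dictionary}
The bond and site hypergraphs of $G$ have the following properties.
\begin{enumerate}
\item[\emph{(i)}] $p_c=1-e^{-\beta_cJ}$.
\item[\emph{(ii)}] $\vartheta$ has a positive lower bound depending only on $d$ and the number of orbits of $\Gamma$ on $V(G)$.
\item[\emph{(iii)}] $J(\partial W)\ge c_d\,h(|W|)\,|W|$ for finite nonempty $W$, where $c_d=\frac12(d+1)^{-2}$. For the bond hypergraph of a transitive graph one can take $c_d=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The susceptibilities of the graph and hypergraph models are finite together, so (i) is the sharpness of the phase transition \cite{AB,AV}.

For (ii), counting paths shows that $\chi_\beta\le2$ when $\beta\le1/(2\Delta)$, so that the ratio defining $\vartheta$ is then at least $1/2$. For larger $\beta$, each hyperedge is open with probability at least some $p_0=p_0(d)>0$. If there are $k$ orbits on $V$, then every point is joined to every orbit by a path of length at most $k$. Given $x$, choose $y$ within distance $k$ of $x$ with $\chi_\beta(y)=\chi_\beta$. For each $z$, choose $\pi(z)\in[x]$ within distance $k$ of $z$. Harris's inequality gives $\tau_\beta(x,\pi(z))\ge p_0^{2k}\tau_\beta(y,z)$. The fibres of $\pi$ have size bounded in terms of $d$ and $k$, so summing over $z$ proves (ii).

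Part (iii) is immediate for bonds. For sites, let $U=\{x:e_x\subseteq W\}$ and $U'=\{x:e_x\in\partial W\}$. Every edge of $\partial_EU$ has an endpoint in $U'$, so $d|U'|\ge h(|W|)|U|$. Hence $|W|\le(d+1)(|U|+|U'|)\le(d+1)^2|U'|/h(|W|)$.
\end{proof}

We use the Harris and BK inequalities and Russo's formula freely; see \cite[Chapter 2]{Grimmett}. We also need the following inequality.

\begin{thm}[Kozma--Nitzan inequality]\label{thm:KN}
Let $u(x)=\bP_\beta(x\lr D)$ for some $D\subseteq V$, or let $u=T_\beta f$ for some $f\ge0$. Then for every $x\in V$ and nonempty $B\subseteq V$,
\[
u(x)\ge\bP_\beta(x\lr B)\inf_{b\in B}u(b).
\]
\end{thm}

Conjectured in \cite{KN}, this was first proven by AI systems in 2026. See \cite[\S1]{OAIc} for the history and \cite{BR,Gouere} for expositions. The hypergraph form is in \cite[\S2]{OAIc}, and for completeness we recall that proof in Appendix~\ref{app}.

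The next lemma carries some familiar estimates over to hypergraphs. Part (i) corresponds to \cite[Lemma 2.4]{Hhyp}, and part (ii) is the tree-graph bound of \cite{AN}. The supremum over subgraphs in the proof of (iii) is a device from \cite{KNach}. Define $A(x,y)=\sum_{e\ni x,y}J_e$. This matrix is symmetric with row sums at most $\Delta$, so $\|A\|_{q\to q}\le\Delta$ for all $q$.

\begin{lemma}\label{lem:standard}
The following hold for $\beta<\beta_c$ and $x\in V$.
\begin{enumerate}
\item[\emph{(i)}] $T_{\beta+s}\le\sum_{k\ge0}(sT_\beta A)^kT_\beta$ entrywise, for every $s\ge0$.
\item[\emph{(ii)}] $\bE_\beta|K_x|^2\le(1+\beta\Delta^2)\chi_\beta^3$.
\item[\emph{(iii)}] $\bP_\beta\bigl(\operatorname{rad}(K_x)\ge k\lceil3\chi_\beta\rceil\bigr)\le3^{-k}$ for every integer $k\ge0$.
\item[\emph{(iv)}] If $J(\partial W)\ge h|W|$ for all finite $W$, then $\beta h\le1$.
\end{enumerate}
\end{lemma}

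\begin{proof}
(i) Realise $\bP_{\beta+s}$ as the union of independent samples of $\bP_\beta$ and $\bP_s$. Cut an open path at the hyperedges missing from the first sample, and apply the BK inequality and \eqref{eq:pe}.

(ii) If $y,z\in K_x$, then there are open paths to $x$, $y$ and $z$, using disjoint sets of hyperedges, that start either at a common point or at points of one further open hyperedge. By BK, these two possibilities contribute at most $\chi_\beta^3$ and $\beta\Delta^2\chi_\beta^3$ to the sum over $y$ and $z$.

(iii) Let $r=\lceil3\chi_\beta\rceil$. Let $g(k)$ be the supremum of $\bP_\beta(\operatorname{rad}(K_x)\ge kr)$ over all $x$ and all hypergraphs obtained by deleting hyperedges. In any such hypergraph, the intrinsic spheres $S_j$ about $x$ satisfy $\bE_\beta|S_j|\le1/3$ for some $1\le j\le r$. Reveal the hyperedges meeting $S_0\cup\dots\cup S_{j-1}$, which determines $S_j$. If $\operatorname{rad}(K_x)\ge(k+1)r$, then some point of $S_j$ has a cluster of radius at least $kr$ among the unrevealed hyperedges. Thus $g(k+1)\le g(k)/3$.

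(iv) If $e\in\partial K_x$, then $e$ is closed and opening it enlarges $K_x$. By \eqref{eq:pe},
\[
\beta h\chi_\beta(x)\le\sum_e\beta J_e\bP_\beta(e\in\partial K_x)
\le\sum_e\bP_\beta(e\text{ is open and closing it shrinks }K_x).
\]
Some set of at most $|K_x|-1$ open hyperedges connects $K_x$, and it contains every $e$ counted on the right. The right side is therefore at most $\chi_\beta(x)$.
\end{proof}

Part (i) implies that
\begin{equation}\label{eq:sprinkle}
\|T_{\beta+s}\|_{q\to q}\le\frac{\|T_\beta\|_{q\to q}}{1-s\Delta\|T_\beta\|_{q\to q}}
\qquad\text{whenever }s\Delta\|T_\beta\|_{q\to q}<1.
\end{equation}
Taking $q=1$ shows that $1/\chi_\beta$ is $\Delta$-Lipschitz. Consequently, if $\beta_c<\infty$ and $X\ge1$, then
\[
\beta(X):=\sup\{\beta:\chi_\beta\le X\}
\]
is less than $\beta_c$ and satisfies $\chi_{\beta(X)}=X$. Moreover $\beta(2)\ge\beta_\circ:=1/(2\Delta)$.

\section{Geometric preliminaries}\label{sec:geometry}

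This section isolates what we use about the geometry. For a finite set $\Lambda\subseteq V$ and $\eta\in(0,1]$, define the \textbf{interior}
\[
I_{\beta,\eta}(\Lambda)=\{x:\bP_\beta(x\lr V\setminus\Lambda)<\eta\}\subseteq\Lambda.
\]
It shrinks when $\beta$ increases or $\eta$ decreases. For $\beta<\beta_c$ let
\[
\nu_\beta(x,y)=\frac{\tau_\beta(x,y)\one(y\in[x])}{\bE_\beta|K_x\cap[x]|}.
\]
The denominator is constant on orbits, so $\nu_\beta$ is a symmetric, $\Gamma$-invariant stochastic matrix.

Let $\mu$ be an increasing function on the finite subsets of $V$, with $\mu(\emptyset)=0$ and $1\le\mu(W)\le2|W|$ for $W\neq\emptyset$. Given $\eps\in(0,1/2]$ and $v\le\infty$, we call $\mu$ an \textbf{$\eps$-gauge up to volume $v$} if the following hold for all finite $W$ and $\Lambda$.
\begin{enumerate}
\item[(G1)] If $|\Lambda|\le v$, then $\mu(I_{\beta_\circ,\eps}(\Lambda))\le e^{-\eps}\mu(\Lambda)$.
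\item[(G2)] If $\beta<\beta_c$ and $\nu_\beta(x,\Lambda)\ge1-\eps/4$ for all $x\in W$, then $\mu(W)\le e^{\eps}\mu(\Lambda)$.
\end{enumerate}
In words, removing one layer makes a set smaller, while a step of $\nu_\beta$ cannot squeeze a set into a much smaller one.

\subsection{Gauges from isoperimetry}

\begin{lemma}\label{lem:counting}
Suppose that $J(\partial W)\ge h|W|$ for all finite $W$ with $|W|\le v$, where $0<h\le1$. Then cardinality is an $\eps$-gauge up to volume $v$ for every $\eps\le h/(8\Delta)$.
\end{lemma}

\begin{proof}
Let $|\Lambda|\le v$. For $x\in\Lambda$, let $j(x)\le1$ be the total weight of the hyperedges of $\partial\Lambda$ containing $x$. Since $\sum_{x\in\Lambda}j(x)\ge h|\Lambda|$, at least $h|\Lambda|/2$ points have $j(x)\ge h/2$. Each of them satisfies
\[
\bP_{\beta_\circ}(x\lr V\setminus\Lambda)\ge1-e^{-h/(4\Delta)}\ge h/(8\Delta),
\]
which proves (G1). For (G2), the columns of $\nu_\beta$ sum to one, so $(1-\eps/4)|W|\le\sum_{x\in W}\nu_\beta(x,\Lambda)\le|\Lambda|$.
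\end{proof}

\subsection{Gauges from affine actions}

The isoperimetry of a group such as $\Z_2\wr\Z$ is too weak for cardinality to serve our purposes. We replace it by a count of separated points on a line. The construction is modelled on the usual ping-pong argument for affine groups, as in \cite{Breuillard}.

\begin{lemma}\label{lem:affine}
Let $G$ be as in Theorem~\ref{thm:triangle}(b), and consider its bond or site hypergraph. For a suitable choice of $\Gamma$, there is a function $\mu$ that is an $\eps$-gauge up to volume $\infty$ for all sufficiently small $\eps$.
\end{lemma}

\begin{proof}
We use a theorem of Groves, in the form of \cite[Theorem 1.2]{BC}: a finitely generated virtually solvable group that is not virtually nilpotent has a finite-index subgroup mapping to the affine group of some field, with image not virtually nilpotent. Pulling back from the quotient, we obtain a finite-index subgroup $\Gamma$ of our group and an action $z\mapsto a_\gamma z+b_\gamma$ of $\Gamma$ on a field, which we may take to be finitely generated. Thus
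\[
a_{\gamma\sigma}=a_\gamma a_\sigma,\qquad b_{\gamma\sigma}=a_\gamma b_\sigma+b_\gamma.
\]
By left multiplication, $\Gamma$ acts on $V$ with finitely many orbits and with stabilisers of order at most $2$.

Some $a_\gamma$ has infinite order, since otherwise the image would be virtually abelian. By \cite[Lemma 4.1]{Tits}, an element of infinite order in a finitely generated field has absolute value different from $1$ under some embedding in a local field. We therefore have an absolute value $|\cdot|$ and an element $u\in\Gamma$ with $|a_u|\le1/2$. The image is nonabelian, so some commutator $t$ has $a_t=1$ and $b_t\ne0$. After conjugating by a dilation we may assume that $b_t=1$.

Call a finite set $S\subseteq\Gamma$ \emph{separated} if $a_\gamma$ takes a single value $a$ on $S$ and $|b_\gamma-b_{\gamma'}|\ge2|a|$ for distinct $\gamma,\gamma'\in S$. For such a set:
\begin{enumerate}
\item $S\sigma$ is separated whenever $|a_\sigma|\le1$, because the differences of the values of $b$ are unchanged.
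\item $Su\cup Stu$ is separated and has $2|S|$ elements. Indeed, the values of $b$ on it are $b_\gamma+ab_u$ and $b_\gamma+ab_u+a$ for $\gamma\in S$, and any two of these differ by at least $|a|\ge2|aa_u|$.
\end{enumerate}
Let $O\subseteq V$ be a set of orbit representatives, and put
\[
\mu(W)=\max\{|S|:S\text{ is separated and }So\subseteq W\text{ for some }o\in O\}.
\]
This function is increasing, and $1\le\mu(W)\le2|W|$ for nonempty $W$.

Take $\eps\le1/2$ smaller than $\tau_{\beta_\circ}(o,uo)$ and $\tau_{\beta_\circ}(o,tuo)$ for every $o\in O$. If $\gamma o\in I_{\beta_\circ,\eps}(\Lambda)$, then $\gamma uo$ and $\gamma tuo$ must both lie in $\Lambda$. By item 2, $\mu(\Lambda)\ge2\mu(I_{\beta_\circ,\eps}(\Lambda))$, which gives (G1).

For (G2), let $S$ be separated with $So\subseteq W$ and $|S|=\mu(W)$. Choose $\sigma\in\Gamma$ with probability proportional to $\nu_\beta(o,\sigma o)$. This law is invariant under inversion, so $|a_\sigma|\le1$ with probability at least $1/2$. For each $\gamma\in S$, the point $\gamma\sigma o$ has law $\nu_\beta(\gamma o,\cdot)$. Conditionally on $|a_\sigma|\le1$, it therefore lies outside $\Lambda$ with probability at most $\eps/2$. So for some $\sigma$ with $|a_\sigma|\le1$, at least $(1-\eps/2)|S|$ elements $\gamma\in S$ have $\gamma\sigma o\in\Lambda$. By item 1, $\mu(\Lambda)\ge(1-\eps/2)\mu(W)\ge e^{-\eps}\mu(W)$.
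\end{proof}

\section{Escaping from finite sets}\label{sec:escape}

The aim of this section is the following proposition. It says that a set can be shrunk by a factor $e^{-2n}$ at a cost in probability, and in susceptibility, that is subexponential in $n$.

\begin{prop}\label{prop:escape}
There is $n_0=n_0(\Delta,\vartheta)$ with the following property. Let $n\ge\max\{n_0,\beta_c\}$ be a real number, and let $\mu$ be an $n^{-0.29}$-gauge up to volume $v$. Put $\eta=\exp(-n^{0.999})$. Then every finite $\Lambda$ with $|\Lambda|\le v$ satisfies
\[
\mu\bigl(I_{\beta(1/\eta),\eta}(\Lambda)\bigr)\le e^{-2n}\mu(\Lambda).
\]
\end{prop}

The proof rests on the next lemma, which lets every point of a cluster attempt to reach a target. What matters is that the loss involves the susceptibility at the smaller parameter only.

\begin{lemma}\label{lem:attempts}
Let $\alpha\le\beta<\beta_c$, let $D\subseteq V$, and let $\ell\ge1$ be an integer. Let $\psi(z)$ be the $\bP_\alpha$-probability that $z$ is joined to $D$ by an open path of length at most $\ell$. Then for every $x\in V$,
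\[
\bE_\beta\Bigl[\sum_{z\in K_x}\psi(z);\ x\nlr D\Bigr]\le\Delta\ell\chi_\alpha\,\bP_\beta(x\lr D).
\]
\end{lemma}

\begin{proof}
Fix a finite set $K$ disjoint from $D$. For $e\in\partial K$, let $\mathcal D(e,K)$ be the event that $e\setminus K$ is joined to $D$ by an open path of length at most $\ell-1$, none of whose hyperedges meets $K$. Consider an open path of length at most $\ell$ from $z\in K$ to $D$, and let $e$ be its last hyperedge meeting $K$. Then $e\in\partial K$, and for some $a\in e$ the events $\{z\lr a\}$, $\{e\text{ open}\}$ and $\mathcal D(e,K)$ occur disjointly. By the BK inequality,
\[
\sum_{z\in K}\psi(z)
\le\sum_{e\in\partial K}\sum_{a\in e}\sum_{z\in K}\tau_\alpha(z,a)\,\alpha J_e\,\bP_\alpha(\mathcal D(e,K))
\le\Delta\chi_\alpha\sum_{e\in\partial K}\beta J_e\,\bP_\beta(\mathcal D(e,K)).
\]
The event $\{K_x=K\}$ depends only on hyperedges meeting $K$, so it is independent of $\mathcal D(e,K)$. The expectation in the statement is therefore at most
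\begin{equation}\label{eq:closedpiv}
\Delta\chi_\alpha\sum_e\beta J_e\,\bP_\beta\bigl(x\nlr D,\ e\in\partial K_x,\ \mathcal D(e,K_x)\bigr).
\end{equation}

Call $e$ \emph{late} if it is pivotal for $\{x\lr D\}$ and some point of $e$ is joined to $D$ by an open path of length at most $\ell-1$ that does not use $e$. Being late does not depend on the state of $e$. On the event in \eqref{eq:closedpiv}, $e$ is closed and late. By \eqref{eq:pe}, the sum in \eqref{eq:closedpiv} is thus at most the expected number of open late hyperedges.

There are no open late hyperedges unless $x\lr D$. In that case fix an open path from $x$ to $D$. It contains all of them; let $e$ be the first, if there are any. The part of the path up to and including $e$, together with the short path from $e$ to $D$, already connects $x$ to $D$. Every subsequent open pivotal hyperedge must therefore lie on the short path. Hence there are at most $\ell$ open late hyperedges, and the lemma follows.
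\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
Throughout, $n$ is large in terms of $\Delta$ and $\vartheta$. Write $\eps=n^{-0.29}$, and define
\[
\eta_j=(2n^2)^{-5^j},\qquad X_j=\frac1{n^2\eta_j},\qquad\beta_j=\beta(X_j),\qquad k_j=\frac\eps2(8^j+1),\qquad I_j=I_{\beta_j,\eta_j}.
\]
Let $m$ be minimal with $8^m\ge4n^{1.29}$, so that $k_m\ge2n$. Since $1.29\log5/\log8<0.9985$,
\[
\log(1/\eta_m)\le20\,n^{0.9985}\log(2n^2)\le n^{0.999}.
\]
Thus $\eta_m\ge\eta$ and $\beta_m\le\beta(1/\eta)$, which gives $I_{\beta(1/\eta),\eta}(\Lambda)\subseteq I_m(\Lambda)$. It suffices to prove, by induction on $j\le m$, that
\begin{equation}\label{eq:induction}
\mu(I_j(\Lambda))\le e^{-k_j}\mu(\Lambda)\qquad\text{for all finite $\Lambda$ with }|\Lambda|\le v.
\end{equation}
For $j=0$ this follows from (G1), because $\beta_0=\beta(2)\ge\beta_\circ$, $\eta_0\le\eps$ and $k_0=\eps$. Assume \eqref{eq:induction} for some $j<m$. Fix $\Lambda$ and let $D=V\setminus\Lambda$.

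\emph{Concatenation.} Let $\Lambda_0=\Lambda$ and $\Lambda_{i+1}=I_j(\Lambda_i)$. These sets decrease, so the induction hypothesis applies to each of them and gives $\mu(\Lambda_8)\le e^{-8k_j}\mu(\Lambda)$. Every $z\notin\Lambda_{i+1}$ has $\bP_{\beta_j}(z\lr V\setminus\Lambda_i)\ge\eta_j$. By Theorem~\ref{thm:KN} and induction on $i$,
\[
\bP_{\beta_j}(z\lr D)\ge\eta_j^{\,i}\qquad\text{for all }z\notin\Lambda_i.
\]
Let $\psi$ be as in Lemma~\ref{lem:attempts}, with $\alpha=\beta_j$ and $\ell=\lceil n\rceil\lceil3X_j\rceil\le8nX_j$. Lemma~\ref{lem:standard}(iii) and the bound $\eta_j\ge\exp(-n^{0.999})$ give
\begin{equation}\label{eq:psi}
\psi(z)\ge\eta_j^8-3^{-n}\ge\tfrac12\eta_j^8\qquad\text{for all }z\notin\Lambda_8.
\end{equation}

\emph{Raising the parameter.} Let $x\in I_{j+1}(\Lambda)$, so that $\bP_{\beta_{j+1}}(x\lr D)<\eta_{j+1}=\eta_j^5$. By Cauchy--Schwarz, Lemma~\ref{lem:standard}(ii) and the assumption $\beta_c\le n$,
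\[
\bE_{\beta_{j+1}}\bigl[|K_x|;\ x\lr D\bigr]\le\bigl(2n\Delta^2X_{j+1}^3\eta_{j+1}\bigr)^{1/2}=\Delta\sqrt{2/n}\;X_{j+1}.
\]
By \eqref{eq:psi} and Lemma~\ref{lem:attempts},
\[
\bE_{\beta_{j+1}}\bigl[|K_x\setminus\Lambda_8|;\ x\nlr D\bigr]
\le2\eta_j^{-8}\cdot8\Delta nX_j^2\cdot\eta_j^5
=\frac{16\Delta}{n^3\eta_j^5}=\frac{16\Delta}{n}X_{j+1}.
\]
Add these two bounds and divide by $\bE_{\beta_{j+1}}|K_x\cap[x]|\ge\vartheta X_{j+1}$ to get
\[
\nu_{\beta_{j+1}}(x,V\setminus\Lambda_8)\le\frac\Delta\vartheta\Bigl(\sqrt{2/n}+\frac{16}n\Bigr)\le\frac\eps4.
\]
This holds for every $x\in I_{j+1}(\Lambda)$, so (G2) yields
\[
\mu(I_{j+1}(\Lambda))\le e^\eps\mu(\Lambda_8)\le e^{\eps-8k_j}\mu(\Lambda)\le e^{-k_{j+1}}\mu(\Lambda).\qedhere
\]
\end{proof}

\section{Analysis of the two-point function}\label{sec:analysis}

We can now prove the main theorems. For a real number $n_1$, consider two conditions, the second stronger than the first.
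\begin{description}
\item[$\mathrm H(n_1)$:] $\beta_c\le n_1$, and for every $n\ge n_1$ there is an $n^{-0.29}$-gauge up to volume $e^n$.
\item[$\mathrm H^*(n_1)$:] $\beta_c\le n_1$, and for every $n\ge n_1$ cardinality is an $n^{-0.29}$-gauge up to volume $\infty$.
\end{description}
Both theorems follow from the next proposition, whose proof occupies Sections~\ref{sec:volume} and~\ref{sec:weak}.

\begin{prop}\label{prop:main}
For each $L\ge3$ there is $X_*=X_*(\Delta,\vartheta,L)$ such that the following holds. Assume $\mathrm H(n_1)$, and let $\beta<\beta_c$ be such that $\chi:=\chi_\beta\ge\max\{X_*,e^{n_1}\}$. Then
\begin{equation}\label{eq:gamma}
\beta_c-\beta\le\chi^{-4/5}.
\end{equation}
Moreover, for every nonzero $f\ge0$ in $\ell^1(V)$ and every $t\ge\chi^{1-L}\|f\|_1$,
\begin{equation}\label{eq:weak}
t\,\bigl|\{T_\beta f\ge t\}\bigr|\le\chi^{1/10}\|f\|_1.
\end{equation}
If $\mathrm H^*(n_1)$ holds, then \eqref{eq:weak} holds for all $t>0$.
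\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:nonamenable} given Proposition~\ref{prop:main}]
Consider any weighted hypergraph with $J(\partial W)\ge h'|W|$ for all finite $W$, where $0<h'\le1$. We claim that for some $C'=C'(\Delta,\vartheta,q)$,
\begin{equation}\label{eq:general}
\|T_{\beta_c+1/X}\|_{q\to q}\le X,\qquad\text{where }X=\exp\bigl(C'(h')^{-7/2}\bigr).
\end{equation}
By duality we may assume that $q\le2$. Lemmas~\ref{lem:standard}(iv) and~\ref{lem:counting} show that $\beta_c\le1/h'$ and that $\mathrm H^*(n_1)$ holds with $n_1=(8\Delta/h')^{7/2}$. If $C'$ is large, Proposition~\ref{prop:main} therefore applies with $L=3$ and $\beta=\beta(X)$.

We use Marcinkiewicz's interpolation argument. Let $f\ge0$ be finitely supported, and let $f_t=f\one(f>t/(2X))$. Then $T_\beta(f-f_t)\le t/2$, so \eqref{eq:weak} gives $|\{T_\beta f\ge t\}|\le2X^{1/10}\|f_t\|_1/t$. Hence
\[
\|T_\beta f\|_q^q\le2qX^{1/10}\sum_yf(y)\int_0^{2Xf(y)}t^{q-2}\,dt=\frac{2^qq}{q-1}X^{q-9/10}\|f\|_q^q.
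\]
As $q\le2$, this gives $\|T_\beta\|_{q\to q}\le C_qX^{11/20}$. Put $s=2X^{-4/5}$. If $C'$ is large, then $s\Delta\|T_\beta\|_{q\to q}\le1/2$, and \eqref{eq:sprinkle} yields $\|T_{\beta+s}\|_{q\to q}\le2C_qX^{11/20}\le X$. By \eqref{eq:gamma}, $\beta+s\ge\beta_c+1/X$. This proves \eqref{eq:general}.

Now take the bond or site hypergraph of $G$, with $h'=c_dh$ as in Lemma~\ref{lem:dictionary}. The value of $p$ corresponding to $\beta_c+1/X$ exceeds $p_c$ by
\[
e^{-\beta_cJ}\bigl(1-e^{-J/X}\bigr)\ge\frac{e^{-1/h'}}{2dX},
\]
and both stated bounds follow. For bond percolation on a transitive graph we have $\Delta=2$, $\vartheta=1$ and $h'=h$, so the constant depends only on $q$.
\end{proof}

\begin{remark}\label{rem:long}
The proof of \eqref{eq:general} does not use local finiteness. It applies, with $\Delta=2$ and $\vartheta=1$, to long-range percolation on any nonamenable transitive weighted graph with total weight $1$ at each vertex. There too $\beta_c$ is the usual critical point, by sharpness \cite{AV,DCT}.
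\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:triangle} given Proposition~\ref{prop:main}]
In both cases $G$ has superlinear growth. By \cite{DGRSY} its bond threshold is less than $1$, and since degrees are bounded so is its site threshold. Thus $\beta_c<\infty$. Condition $\mathrm H(n_1)$ then holds for some $n_1$. In case (a) this follows from Lemmas~\ref{lem:dictionary} and~\ref{lem:counting}, because $2/7<0.29$. In case (b) it follows from Lemma~\ref{lem:affine}.

We may assume that $r\le2$. Apply Proposition~\ref{prop:main} with $L=2r/(r-1)$, for $\beta$ in a sufficiently short interval $[\beta',\beta_c)$. Let $f\ge0$ have $\|f\|_1=1$, so that $T_\beta f\le1$. Put $t_0=\chi^{1-L}$, and write $T_\beta f=g+g'$ with $g=T_\beta f\,\one(T_\beta f\ge t_0)$. By \eqref{eq:weak},
\[
\|g\|_1=t_0|\{T_\beta f\ge t_0\}|+\int_{t_0}^1|\{T_\beta f\ge t\}|\,dt\le\chi^{1/10}(1+L\log\chi)\le\chi^{1/5}.
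\]
Also $\|g'\|_r^r\le t_0^{r-1}\chi=\chi^{-r}$. It follows that $\|T_\beta\|_{1\to r}\le2\chi^{1/5}$. Using the same decomposition for $f=\one_x$, and then \eqref{eq:gamma}, we obtain
\[
\|T_\beta AT_\beta\one_x\|_r\le2\chi^{1/5}\Delta\|g\|_1+\chi\Delta\|g'\|_r\le3\Delta\chi^{2/5}\le3\Delta(\beta_c-\beta)^{-1/2}.
\]
By Lemma~\ref{lem:standard}(i), each $\tau_\beta(x,y)$ is locally Lipschitz on $[0,\beta_c)$, with derivative at most $(T_\beta AT_\beta)(x,y)$ almost everywhere. It is left-continuous at $\beta_c$, being a supremum of continuous increasing functions. Minkowski's inequality now gives
\[
\sup_x\|T_{\beta_c}\one_x\|_r\le\chi_{\beta'}+3\Delta\int_{\beta'}^{\beta_c}(\beta_c-\beta)^{-1/2}\,d\beta<\infty.
\]
Finally, the inequality $3abc\le(ab)^{3/2}+(bc)^{3/2}+(ca)^{3/2}$ shows that $\nabla_{p_c}\le\bigl(\sup_x\sum_y\tau_{p_c}(x,y)^{3/2}\bigr)^2$.
\end{proof}

\subsection{The volume of the clusters meeting a set}\label{sec:volume}

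Let $\Phi_\beta(B)=\sum_x\bP_\beta(x\lr B)$. The union bound gives $\Phi_\beta(B)\le\chi_\beta|B|$, and we now show that this is not far from sharp.

\begin{lemma}\label{lem:Phi}
Under the hypotheses of Proposition~\ref{prop:main}, with $X_*$ sufficiently large, $\Phi_\beta(B)\ge\chi^{9/10}|B|$ whenever $|B|\le\chi^L$. If $\mathrm H^*(n_1)$ holds, the same is true for all finite $B$.
\end{lemma}

\begin{proof}
Let $n=(L+3)\log\chi\ge n_1$, and let $\eta=\exp(-n^{0.999})$, which is $\chi^{-o(1)}$ as $\chi\to\infty$. For large $X_*$ we have $n\ge n_0$ and $\alpha:=\beta(1/\eta)\le\beta$. Define
\[
\Lambda=\bigl\{z:\bE_\beta[|K_z|;\ z\lr B]\ge\vartheta\chi/2\bigr\}.
\]
By Lemma~\ref{lem:standard}(ii),
\[
\sum_z\bE_\beta[|K_z|;\ z\lr B]\le\sum_{b\in B}\bE_\beta|K_b|^2\le2n\Delta^2\chi^3|B|,
\]
so $|\Lambda|\le\chi^3|B|$ for large $X_*$.

At least half of the points of $B$ lie outside $I=I_{\alpha,\eta}(\Lambda)$. Indeed, if $|B|\le\chi^L$ then $|\Lambda|\le e^n$, so Proposition~\ref{prop:escape} gives $\mu(I)\le2e^{-n}<1$ and $I$ is empty. Under $\mathrm H^*(n_1)$ it gives $|I|\le e^{-2n}\chi^3|B|\le|B|/2$, whatever the size of $B$.

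Let $\ell=\lceil2\eta^{-2}\rceil\le3\eta^{-2}$. By Markov's inequality, every $b\in B\setminus I$ satisfies
\[
\bP_\alpha\bigl(b\lr V\setminus\Lambda,\ |K_b|\le\ell\bigr)\ge\eta-\frac1{\eta\ell}\ge\frac\eta2.
\]
So under $\bP_\alpha$, the expected number of clusters of size at most $\ell$ that meet both $B$ and $V\setminus\Lambda$ is at least $\eta|B|/(4\ell)$. Each such cluster contains a point outside $\Lambda$ that is within intrinsic distance $\ell$ of $B$. With $\psi$ as in Lemma~\ref{lem:attempts} for $D=B$, this shows that
\[
\sum_{z\notin\Lambda}\psi(z)\ge\frac{\eta|B|}{4\ell}.
\]
Every $z\notin\Lambda$ has $\bE_\beta[|K_z|;\ z\nlr B]\ge\vartheta\chi/2$. Summing Lemma~\ref{lem:attempts} over $x$ therefore gives
\[
\frac{\Delta\ell}{\eta}\,\Phi_\beta(B)\ge\sum_z\psi(z)\,\bE_\beta[|K_z|;\ z\nlr B]\ge\frac{\vartheta\eta}{8\ell}\chi|B|.
\]
Thus $\Phi_\beta(B)\ge\vartheta\eta^6\chi|B|/(72\Delta)$, which is at least $\chi^{9/10}|B|$ for large $X_*$.
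\end{proof}

\subsection{The susceptibility and the weak-type bound}\label{sec:weak}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We begin with \eqref{eq:weak}. The set $B=\{T_\beta f\ge t\}$ has at most $\chi\|f\|_1/t$ points, so Lemma~\ref{lem:Phi} applies to it in the stated range of $t$. Theorem~\ref{thm:KN} gives $T_\beta f(x)\ge t\,\bP_\beta(x\lr B)$ for every $x$. Summing over $x$,
\[
\chi\|f\|_1\ge t\,\Phi_\beta(B)\ge t\chi^{9/10}|B|,
\]
which is \eqref{eq:weak}.

For \eqref{eq:gamma}, let $K$ be finite and let $e\in\partial K$. Write $M(e,K)$ for the expected number of points joined to $e\setminus K$ by an open path none of whose hyperedges meets $K$. Splitting a path from $K$ at its last hyperedge meeting $K$ shows that
\[
\Phi_\beta(K)-|K|\le\sum_{e\in\partial K}\beta J_eM(e,K).
\]
Given $K_x=K$, opening $e$ adds $M(e,K)$ points to $K_x$ on average. By Russo's formula, which is a lower bound in infinite volume, the increasing function $\chi_\beta(x)$ satisfies
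\[
\beta\frac{d}{d\beta}\chi_\beta(x)\ge\bE_\beta\sum_{e\in\partial K_x}\beta J_eM(e,K_x)\ge\bE_\beta\Phi_\beta(K_x)-\chi
\]
wherever it is differentiable. Since $\beta_c\le n_1\le\log\chi$, Lemma~\ref{lem:standard}(ii) gives $\bE_\beta[|K_x|;\,|K_x|>\chi^3]\le1+\Delta^2\log\chi$. Applying Lemma~\ref{lem:Phi} on the event $|K_x|\le\chi^3$, we find for large $X_*$ that
\[
\beta_c\frac{d}{d\beta}\chi_\beta(x)\ge\chi^{9/10}\bigl(\vartheta\chi-1-\Delta^2\log\chi\bigr)-\chi\ge\frac\vartheta2\chi_\beta(x)^{19/10}.
\]
The hypotheses persist when $\beta$ increases, so this inequality holds almost everywhere on $[\beta,\beta_c)$. Integrating the derivative of the nonnegative decreasing function $\chi_\beta(x)^{-9/10}$ gives
\[
\chi_\beta(x)^{-9/10}\ge\frac{9\vartheta}{20\beta_c}(\beta_c-\beta).
\]
Choosing $x$ with $\chi_\beta(x)=\chi$, we conclude that $\beta_c-\beta\le3\vartheta^{-1}\chi^{-9/10}\log\chi\le\chi^{-4/5}$.
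\end{proof}

\section{Closing remarks and open problems}\label{sec:closing}

\subsection{The thresholds $p_{q\to q}$ need not be distinct}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
Let $H$ be a Cayley graph of $\Z_2\wr\Z$, and let $p_*=p_c(H)<1$. By Theorem~\ref{thm:triangle}, $S=\sum_y\tau^H_{p_*}(x,y)^{q_0}$ is finite. Choose $m$ with $p_*^mS<1$. The corresponding Cayley graph of $(\Z_2\wr\Z)*\Z_2$ is a tree-like arrangement of copies of $H$, with one bridge at each vertex. Let $G$ be obtained from it by replacing each bridge with a path of length $m$. Then $G$ is quasi-transitive and nonamenable.

The restriction of $T_p$ to a copy of $H$ is $T_p^H$. Since $H$ is amenable, testing on F\o lner sets shows that $\|T_p^H\|_{2\to2}$ equals the susceptibility of $H$. Hence $p_{2\to2}(G)\le p_*$. As $p_{q\to q}$ is nondecreasing on $[1,2]$ by Riesz--Thorin, it remains to show that $T_p$ is bounded on $\ell^{q_0}$ for $0<p<p_*$. By Harris's inequality it suffices to consider the vertices lying in copies of $H$.

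Choose a root copy. Every other copy $C$ has a vertex $c$ joined by a path of length $m$ to a vertex $c'$ of its parent copy. Put $U(x,c')=p^m\tau_p^H(x,c)$ for $x\in C$, and let the other entries of $U$ vanish. Let $N$ be the block-diagonal matrix with one block $T_p^H$ for each copy. It is bounded on $\ell^{q_0}$ because $p<p_*$. Connection probabilities factorise across bridges, so entrywise
\[
T_p\le\Bigl(\sum_{k\ge0}U^k\Bigr)N\Bigl(\sum_{k\ge0}U^k\Bigr)^{\!\top}.
\]
Each row of $U$ has at most one nonzero entry. For $q_0\le s<\infty$ we therefore have
\[
\|U\|_{s\to s}^s\le\sup_y\sum_xU(x,y)^s\le p_*^mS<1.
\]
Taking $s=q_0$ bounds the first factor on $\ell^{q_0}$, and taking $s=q_0/(q_0-1)$ bounds the last.
\end{proof}

\subsection{What remains open}

\begin{question}
Does every quasi-transitive graph of exponential growth satisfy the triangle condition?
\end{question}

For a Cayley graph of exponential growth, the general isoperimetric bound is only $h(v)\ge c/\log2v$ \cite{CSC}. With this bound, exhausting a set of size $e^n$ takes about $n^2$ layers, whereas Proposition~\ref{prop:escape} can afford about $n^{1.29}$. To answer the question by our method, one would need either a better gauge for general groups or an induction in which $\log5/\log8$ is replaced by a number below $1/2$.

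We also do not expect the dependence on $h$ in Theorem~\ref{thm:nonamenable} to be sharp. Comparison with branching random walk suggests the following.

\begin{question}
Is there a universal $c>0$ such that bond percolation on every transitive graph of degree $d$ has $p_{2\to2}-p_c\ge ch^2/d$?
\end{question}

\appendix
\section{The Kozma--Nitzan inequality}\label{app}

The argument in this appendix is that of \cite[\S2]{OAIc}, and nothing in it is new.

\begin{proof}[Proof of Theorem~\ref{thm:KN}]
By monotone convergence we may assume first that $B$ is finite, and then that the hypergraph is finite. In both cases of the theorem, $u(y)=\bE F_0(K_y)$ for a nonnegative increasing set function $F_0$. We may assume that $x\notin B$. List $B$ as $x_1,\ldots,x_{n-1}$, and put $x_n=x$ and $Z_k=\{x_i:i<k\}$.

Let $\mathcal U_k$ be the family of sets that contain $x_k$ and are disjoint from $Z_k$. For a function $F$ on $\mathcal U_k$, define $w_k^F\in\mathbb R^n$ and $\bar F\in\mathbb R$ by
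\[
w_k^F(i)=\bE\bigl[F(K_{x_k});\ x_i\lr x_k,\ x_k\nlr Z_k\bigr],\qquad\bar F=\bE\bigl[F(K_{x_k})\mid x_k\nlr Z_k\bigr].
\]
The vectors $w_k:=w_k^1$ form a basis, since $w_k(i)=0$ for $i<k$ and $w_k(k)>0$. Let $\mathcal C_k$ be the closed convex cone generated by $w_k,\ldots,w_n$, with $\mathcal C_{n+1}=\{0\}$. We show by downward induction on $k$ that
\begin{equation}\label{eq:cone}
w_k^F-\bar Fw_k\in\mathcal C_{k+1}\qquad\text{for every nonnegative increasing }F.
\end{equation}
Note that \eqref{eq:cone} implies $w_k^F\in\mathcal C_k$.

Write $s=x_k$ and $Z=Z_k$. Let $K^U(S)$ be the set of points connected to $S$ after the hyperedges meeting $U$ are deleted, and write $K(S)=K^\emptyset(S)$ and $Y_U=K^U(Z)$. For $Y\supseteq Z$ with $s\notin Y$, put $c(Y)=\bE F(K^Y(s))$. Define
\begin{align*}
\Pi F(U)&=\bE\,c(Y_U)&&\text{for }U\in\mathcal U_k,\\
R(U)&=\bE\bigl[F(K^{Y_U}(s))-F(K^U(s));\ s\notin Y_U\bigr]&&\text{for $U$ disjoint from }Z_{k+1}.
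\end{align*}
Enlarging $U$ shrinks both $Y_U$ and $K^U(s)$, and $K^U(s)\subseteq K^{Y_U}(s)$ when $s\notin Y_U$. So $\Pi F$ and $R$ are nonnegative and increasing. Conditioning on $Y_U$ reveals nothing about the hyperedges disjoint from it, so the term $F(K^{Y_U}(s))$ in $R$ may be replaced by $c(Y_U)$.

Conditioning on $K(Z)$ shows that
\[
\bE\bigl[F(K_s)-c(K(Z));\ s\nlr Z,\ x_i\nlr Z\bigr]=0.
\]
On conditioning on $K_s$, the part of this expectation where $x_i\lr s$ is seen to equal $w_k^F(i)-w_k^{\Pi F}(i)$. On conditioning on $K_{x_i}$, the remaining part equals $-\bE[R(K_{x_i});\ x_i\nlr Z_{k+1}]$. Splitting the latter according to the first listed point of $K_{x_i}$, and using the induction hypothesis, we get
\[
w_k^F-w_k^{\Pi F}=\sum_{j>k}w_j^R\in\mathcal C_{k+1}.
\]
The $k$th coordinate of this identity says that $\overline{\Pi F}=\bar F$. Also, $\Pi$ is the transition operator of a Markov chain on the finite set $\mathcal U_k$ that jumps from every state to $\{s\}$ with positive probability. Hence $\Pi^tF\to\bar F$ as $t\to\infty$. Summing the identity over $F,\Pi F,\Pi^2F,\ldots$ proves \eqref{eq:cone}.

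Let $\delta_1,\ldots,\delta_n$ be the standard basis. Let $\lambda$ be the linear functional with $\lambda(w_k)=0$ for $k<n$ and $\lambda(\delta_n)=1$. Since $w_n=\bP(x\nlr B)\delta_n$, we have $\lambda\ge0$ on $\mathcal C_1$. For $k<n$, let $F$ be the indicator of meeting $\{x_{k+1},\ldots,x_n\}$. Then $\bar F<1$ and
\[
w_k^F-\bar Fw_k=(1-\bar F)\bigl(w_k-w_k(k)\delta_k\bigr),
\]
so \eqref{eq:cone} gives $c_k:=-\lambda(\delta_k)\ge0$. Applying $\lambda$ to $\sum_kw_k=(1,\ldots,1)$ gives $\sum_{k<n}c_k=\bP(x\lr B)$. Applying it to $\sum_kw_k^{F_0}=(u(x_i))_{i\le n}\in\mathcal C_1$ gives $u(x)\ge\sum_{k<n}c_ku(x_k)$, and the theorem follows.
\end{proof}

\end{document}
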